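\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}

\title{Nonuniqueness in Electrical Impedance Tomography for Conductivities of Bounded Variation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask whether boundary measurements determine the conductivities admitted by total variation regularization. In every dimension $d\ge3$ the answer is negative. For each $p<2$ we construct distinct scalar conductivities in $W^{1,p}$ with the same full Dirichlet-to-Neumann map. They are bounded, uniformly positive and equal to one near the boundary. In particular, uniqueness in Calder\'on's problem fails in $\mathrm{BV}$. The proof builds conductivities of finite depth with a uniform gradient bound, and passes to the limit by compactness and the $L^1$ continuity of the forward map.\\
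\textbf{Keywords}: electrical impedance tomography, Calder\'on problem, nonuniqueness, bounded variation
\end{abstract}

\section{Introduction}

Electrical impedance tomography (EIT) images the interior of a body from currents and voltages measured on its surface. Its mathematical form is Calder\'on's problem \cite{Cal}: does the Dirichlet-to-Neumann map of the equation $\dv(\gamma\nabla u)=0$ determine the conductivity $\gamma$? The conductivities met in practice have jumps, and reconstructions are therefore often penalized by their total variation. The natural class of unknowns is then $\mathrm{BV}\cap L^\infty$.

In the plane, uniqueness holds for all bounded measurable conductivities \cite{AP}. For $d\ge3$ it is known for smooth \cite{SU}, Lipschitz \cite{CR} and $W^{1,d}$ conductivities \cite{Hab,CJLT}. For $d=3$ it is also known for H\"older exponents above approximately $0.8146$ \cite{Hol}. In the opposite direction, a recent preprint \cite{OAI} gives two bounded measurable conductivities in three dimensions with the same data. A further preprint \cite{Rev} obtains nonuniqueness in $W^{s,q}$ under the condition $sq<1/2$, by repeatedly replacing a tensor conductivity with scalar ones.

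These results leave the class $\mathrm{BV}$ undecided, and the gap matters for imaging. Rondi \cite{Ron} analyzed total variation regularization for EIT. Gehre, Jin and Lu \cite{GJL} proved that its finite element approximations converge, along subsequences, to a minimizer of the Tikhonov functional. To conclude that such reconstructions approach the true conductivity, one needs uniqueness in $\mathrm{BV}$. To our knowledge this has been open for $d\ge3$, and no counterexample with an integrable gradient has been published.

We show that uniqueness fails in $W^{1,p}\cap L^\infty$ for every $p<2$ and $d\ge3$ (Theorem \ref{thm:main}). This covers $\mathrm{BV}$ and, by interpolation, all spaces $W^{s,q}$ with $0<s\le1$ and $sq<2$. The main task is to find a conductivity whose solutions are all constant on a Cantor set of positive capacity. We use the principle behind \cite{GJL}: a gradient bound makes conductivities compact in $L^1$, and $L^1$ convergence of conductivities forces strong convergence of potentials. It allows us to work with finite sets, to rebuild the conductivity from the inside out at every stage, and to extract a limit afterwards. Each stage then has to control just one solution, and this can be done with a bound on the gradient.

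Several other ingredients have a history. The use of nested copies of one block to produce a multiplier of the conductivity comes from the line of work \cite{OAI,Rev}. Conformal multipliers gave nonuniqueness for partial anisotropic data in \cite{DKN}. Switching between decaying waves is the classical way to violate unique continuation \cite{Mil,Mes}, and the perturbation is concentrated on small sets in \cite{KN,KT}. The passage from a potential to a conductivity by a Dirichlet problem off the nodal set is taken from \cite{LMNN}.

Section \ref{sec:pre} fixes the notation and geometry. Section \ref{sec:van} constructs a solution that vanishes outside a cell, and Section \ref{sec:tie} uses it to make all solutions agree at two given points. The main theorem is proved in Section \ref{sec:main}, and Section \ref{sec:con} contains some remarks. The letters $C$ and $c$ denote positive constants that may change from line to line.

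\section{Preliminaries}\label{sec:pre}

\subsection{The conductivity equation}

Let $\Omega\subset\R^d$, $d\ge3$, be a bounded Lipschitz domain. A \emph{conductivity} is a measurable scalar function bounded above and below by positive constants. An $H^1_{\rm loc}$ weak solution of $\dv(\gamma\nabla h)=0$ is called \emph{$\gamma$-harmonic}. We use the maximum principle, the De Giorgi--Nash estimate and Moser's Harnack inequality as in \cite[Chapter 8]{GT}. The Dirichlet-to-Neumann map is
\[
\langle\Lambda_\gamma f,\eta\rangle=\int_\Omega\gamma\nabla u\cdot\nabla\eta\,dx,\qquad \eta\in H^1(\Omega),
\]
where $u$ is $\gamma$-harmonic with trace $f$.

We shall often use Liouville's identity
\begin{equation}\label{eq:liou}
m^2\nabla(\psi/m)\cdot\nabla\eta=\nabla\psi\cdot\nabla(m\eta)-\nabla m\cdot\nabla(\psi\eta).
\end{equation}
Taking $\psi=mh$ and replacing $\eta$ by $\eta/m$ gives the first lemma.

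\begin{lem}\label{lem:liou}
Let $m\in H^1_{\rm loc}$ be bounded between positive constants and solve $\dv(\gamma\nabla m)=qm$ with $q$ bounded. If $h$ is $m^2\gamma$-harmonic, then $\dv(\gamma\nabla(mh))=q\,mh$.
\end{lem}

The second lemma is the Dirichlet version of \cite[Lemma 2.2]{GJL}.

\begin{lem}\label{lem:cont}
Let $\gamma_n$ be conductivities with common bounds and $\gamma_n\to\gamma$ in $L^1(\Omega)$. Let $u_n,u\in H^1(\Omega)$ be $\gamma_n$- and $\gamma$-harmonic with the same trace. Then $u_n\to u$ in $H^1(\Omega)$ and locally uniformly.
\end{lem}
\begin{proof}
By density we may assume that the trace is Lipschitz. Meyers' estimate \cite{Mey,Gro} gives $\nabla u\in L^s(\Omega)$ for some $s>2$. Testing both equations with $u_n-u$ yields
\[
\|\nabla(u_n-u)\|_{L^2}\le C\|\gamma_n-\gamma\|_{L^{2s/(s-2)}}\|\nabla u\|_{L^s}\to0 .
\]
The De Giorgi--Nash estimate gives local uniform convergence.
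\end{proof}

\subsection{A self-similar cell}

Fix $p\in(1,2)$ and a ratio $\kappa>0$ with
\begin{equation}\label{eq:kappa}
2\kappa^{d-p}<1<2\kappa^{d-2}.
\end{equation}
Let $\Pi$ be an open box with sides proportional to $1,2^{1/d},\dots,2^{(d-1)/d}$ and $\overline\Pi\subset\Omega$. Halving its longest side gives two boxes congruent to $2^{-1/d}\Pi$. Since $\kappa<2^{-1/d}$, there are similarities $S_1,S_2$ of ratio $\kappa$ such that $S_1\overline\Pi$ and $S_2\overline\Pi$ are disjoint subsets of $\Pi$. Choose smooth convex domains with
\[
S_1\overline\Pi\cup S_2\overline\Pi\subset Q\Subset Q'\Subset Q''\subset\Pi ,
\]
and put $P_i=S_iQ''$. For a word $\alpha=i_1\cdots i_n$ let $S_\alpha=S_{i_1}\circ\cdots\circ S_{i_n}$ and $|\alpha|=n$.

Let $t(x)=\dist(x,\partial Q)$ and $U_n=\{x\in Q:t(x)<nt_0\}$. Here $t_0$ is so small that $t$ is smooth on $U_4$ and $\overline U_4$ does not meet $S_1\overline\Pi\cup S_2\overline\Pi$. We write $U=U_1$.

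\section{A solution that vanishes outside the cell}\label{sec:van}

In this section we construct a $W^{1,p}$ conductivity and a nontrivial solution in the collar $U$ that continues by zero across $\partial Q$. We first superpose wave packets that are almost harmonic, except in thin tubes. We then turn the error into a potential, and the potential into a conductivity.

\subsection{Wave packets}

On $U_4$ set
\[
k=\frac p{2-p},\quad \Phi=-\lambda t^{-k},\quad \tau=|\nabla\Phi|=k\lambda t^{-k-1},\quad \ell=\varepsilon t,\quad \omega=\tau\ell=k\varepsilon|\Phi| .
\]
There are three parameters. First $\varepsilon$ is fixed small, depending on $d,p,Q$. Then $L$ is taken large. Finally $\lambda\ge\lambda_0(L)$, which makes $\omega$ as large as we wish in terms of $L$. Constants do not depend on $L$ or $\lambda$ unless this is indicated. On a ball $B(x,\ell(x))$ the functions $\tau,\ell,\omega$ are constant up to factors $1+O(\varepsilon)$, and $|\nabla^2\Phi|\le C\tau/t$.

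Choose centers $x_j$, with $\ell_j=\ell(x_j)$, $\omega_j=\omega(x_j)$ and $B_j=B(x_j,\ell_j/4)$, such that
\begin{itemize}
\item[(a)] every $x\in U_3$ satisfies $|x-x_j|\le\ell_j/1000$ for some $j$;
\item[(b)] each ball $B(x_j,\ell_j)$ meets a bounded number of the others;
\item[(c)] $|\Phi(x_i)-\Phi(x_j)|\ge c_1\omega_j$ whenever $i\ne j$ and $B_i\cap B_j\ne\emptyset$.
\end{itemize}
The bound in (b) and the constant $c_1$ depend only on $d$. To obtain such centers, take a maximal set in $U_3$ with $|x_i-x_j|\ge\min(\ell_i,\ell_j)/4000$. Then move each point in turn along $\nabla\Phi$ by at most $\ell_j/4000$. During this move $\Phi(x_j)$ sweeps an interval of length comparable to $\omega_j$, and only boundedly many values must be avoided.

On $B_j$ use orthogonal coordinates $y=(y',y_d)$, centered at $x_j$ and scaled by $\ell_j$, with the $y_d$-axis pointing along $-\nabla\Phi(x_j)$. Thus $B_j=\{|y|<1/4\}$ and
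\begin{equation}\label{eq:taylor}
\Phi=\Phi(x_j)+\omega_j\bigl(-y_d+O(\varepsilon|y|^2)\bigr).
\end{equation}
While we describe one packet, we drop the index $j$ and differentiate in $y$. Put $r=|y'|$ and $F(\zeta)=-(1-i)\zeta-\zeta^2$. Since $F$ is holomorphic,
\begin{equation}\label{eq:outer}
E=r^{-(d-2)/2}e^{\omega F(y_d+ir)}\quad\text{satisfies}\quad \Delta E=-\frac{(d-2)(d-4)}{4r^2}\,E \qquad(r>0).
\end{equation}

We modify $E$ in a tube of radius comparable to $a=L/\omega$. Let $r_a=a\varsigma(r/a)$, where $\varsigma$ is smooth and convex, constant near $0$, and equal to the identity on $[1,\infty)$. Define
\[
\phi=\omega(-y_d-y_d^2-r_a+r_a^2)-\tfrac{d-2}2\log r_a,\qquad \Theta=\omega\operatorname{Im}F(y_d+ir).
\]
Then $E=e^{\phi+i\Theta}$ for $r\ge a$. Moreover $\omega/2\le|\nabla\phi|\le C\omega$ and $|\nabla^2\phi|\le C\omega^2/L$. The same bound holds for $\nabla^2\Theta$ when $r\ge a/2$.

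Take a smooth partition of unity $\{\chi_\iota\}$ subordinate to balls of radius $\sqrt L/\omega$, with bounded overlap and $|\nabla^n\chi_\iota|\le C(\omega/\sqrt L)^n$ for $n\le2$. For each support that meets $\{r\le2a,\ |y|<1/4\}$, pick a point $y_\iota$ of the intersection and a vector $\xi_\iota$ with
\[
\xi_\iota\perp\nabla\phi(y_\iota),\qquad |\xi_\iota|=|\nabla\phi(y_\iota)| .
\]
The admissible vectors fill a sphere of dimension $d-2\ge1$, and $\nabla\Theta$ varies by $O(\omega/\sqrt L)$ on a support that meets $\{r\ge a\}$. We can therefore choose them one after another so that
\begin{equation}\label{eq:sep}
\begin{aligned}
|\xi_\iota\pm\xi_{\iota'}|&\ge c\omega&&\text{if $\iota\neq\iota'$ and the two supports meet},\\
|\xi_\iota\pm\nabla\Theta|&\ge c\omega&&\text{on }\operatorname{supp}\chi_\iota\cap\{r\ge a\}.
\end{aligned}
\end{equation}
Let $\chi$ be a fixed smooth cutoff in the variable $r/a$, equal to $1$ for $r\le a$ and to $0$ for $r\ge2a$. The packet is
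\[
W=e^{\phi}\Bigl[(1-\chi)\cos\Theta+\chi\sum_\iota\chi_\iota\cos(\xi_\iota\cdot y)\Bigr].
\]
On $\operatorname{supp}\chi_\iota$ we have
\[
e^{-\phi-i\xi_\iota\cdot y}\Delta e^{\phi+i\xi_\iota\cdot y}=|\nabla\phi|^2-|\xi_\iota|^2+2i\nabla\phi\cdot\xi_\iota+\Delta\phi=O(\omega^2L^{-1/2}).
\]
The derivatives of the cutoffs contribute terms of the same size. Together with \eqref{eq:outer} this gives
\begin{equation}\label{eq:W}
|W|+\omega^{-1}|\nabla W|\le Ce^\phi,\qquad |\Delta W|\le C\omega^2L^{-1/2}(1+r/a)^{-2}e^\phi .
\end{equation}

We now return to the variable $x$. Let $\sigma(y)$ be a fixed cutoff supported in $|y|<1/4$ and equal to $1$ for $|y|\le1/8$. Let $X$ be the union of the axes $\{r=0\}\cap B_j$. On $U_3$ define
\[
\psi_0=\sum_je^{\Phi(x_j)}\sigma W_j,\qquad A_j=e^{\Phi(x_j)+\phi_j},\qquad A(x)=\max_{j:\,x\in B_j}A_j(x),
\]
\[
H=L^{-1/2}\bigl(1+\tau\dist(\cdot,X)/L\bigr)^{-2}.
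\]
The function $A$ is the amplitude of $\psi_0$, and $H$ bounds its relative error.

\begin{lem}\label{lem:est}
On $U_3$ we have $e^{2\Phi}\le HA\le A\le e^{\Phi/2}$ and
\[
|\nabla\log A|\le C\tau,\quad|\nabla\log H|\le C\tau/L,\quad|\psi_0|\le CA,\quad|\Delta\psi_0|\le C\tau^2HA .
\]
Moreover $\int_{U_3}(\tau H)^p\,dx<\infty$.
\end{lem}
\begin{proof}
By \eqref{eq:taylor},
\[
\log A_j-\Phi=\omega_j\bigl(-r+r^2-y_d^2+O(\varepsilon|y|^2)\bigr)+O(L+\log\omega_j).
\]
For small $\varepsilon$ and large $\lambda$ it follows that on $B_j$
\[
-2|y|-10^{-4}\le(\log A_j-\Phi)/\omega_j\le-\tfrac12|y|^2+10^{-4}.
\]
With (a) we obtain $|\log A-\Phi|\le\omega/100$ and
\begin{equation}\label{eq:dom}
A_j\le e^{-\omega_j/200}A\qquad\text{where }|y|\ge1/8 .
\end{equation}
Thus only packets with $|y|<1/8$ attain the maximum, and the bound for $\nabla\log A$ follows.

Since $\dist(\cdot,X)\le\ell$, we have $|\nabla\log H|\le C\tau/L$ and $H\ge cL^{-1/2}\omega^{-2}\ge e^{-\omega/400}$. As $\omega\le|\Phi|$, the first chain of inequalities follows. On $B_j$ we also have $H\ge cL^{-1/2}(1+r/a)^{-2}$. The bounds for $\psi_0$ now follow from \eqref{eq:W} and (b), with \eqref{eq:dom} controlling the derivatives of $\sigma$.

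Finally, the axis nearest to $x$ belongs to a center with $|x-x_j|\le\ell_j$. Using $r^{d-2}\le r$ and $p>1$, we get
\[
\int_{U_3}(\tau H)^p\le C_L\sum_j\ell_j^{d-p}\omega_j^p\int_0^1\Bigl(1+\frac{\omega_jr}L\Bigr)^{-2p}r\,dr\le C_L\sum_j\ell_j^d\,\ell_j^{-p}\omega_j^{p-2}.
\]
By the choice of $k$, the factor $\ell_j^{-p}\omega_j^{p-2}$ does not depend on $j$. By (b), $\sum_j\ell_j^d<\infty$.
\end{proof}

Next we check that the packets do not cancel.

\begin{lem}\label{lem:nondeg}
For every $\theta>0$ there are $\nu,R,L_0>0$, with $R\ge1$, such that the following holds for $L\ge L_0$, $\lambda\ge\lambda_0(L)$ and $x\in U_2$.
\begin{itemize}
\item[(i)] The set $\{|\psi_0|<\nu A\}$ occupies at most a fraction $\theta$ of $B(x,1/\tau(x))$.
\item[(ii)] $B(x,R/\tau(x))$ contains two balls of radius $\nu/\tau(x)$, on which $\psi_0\ge\nu A$ and $\psi_0\le-\nu A$ respectively.
\end{itemize}
\end{lem}
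\begin{proof}
Take any sequences $L_n\to\infty$, $\lambda_n\ge\lambda_0(L_n)$ and $x^n\in U_2$. Consider the functions $z\mapsto\psi_0(x^n+z/\tau(x^n))/A(x^n)$. On bounded sets each is a sum of boundedly many terms. In the variable $z$, the cutoffs have gradients $O(L_n^{-1/2})$, and the exponents have bounded gradients and Hessians $O(1/L_n)$. By \eqref{eq:dom}, packets whose ball does not contain $x^n$ are negligible. Hence a subsequence converges locally uniformly to
\[
h(z)=\operatorname{Re}\sum_lb_le^{\zeta_l\cdot z},\qquad \zeta_l\cdot\zeta_l=0,\quad\zeta_l\ne0,
\]
where we keep only the terms with $b_l\ne0$. There is at least one such term, because the packet that attains $A(x^n)$ has $\sigma=1$ and its cutoffs sum to one.

We claim that the vectors $\zeta_l,\overline\zeta_l$ are pairwise distinct. We have $\zeta_l\ne\overline\zeta_l$ because $|\operatorname{Im}\zeta_l|=|\operatorname{Re}\zeta_l|$. For two terms of one packet the claim follows from \eqref{eq:sep}. For different packets, let $e=-\nabla\Phi/\tau$. By \eqref{eq:taylor},
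\[
\tau^{-1}e\cdot\nabla\log A_j=-1-2y_d+O(\varepsilon)=-1-2\bigl(\Phi(x_j)-\Phi\bigr)/\omega+O(\varepsilon).
\]
By (c), these numbers differ by at least $c_1$ for different $j$ when $\varepsilon$ is small. So the real parts are distinct.

Thus $h$ is a nonconstant entire harmonic function. Its zero set has measure zero, and it takes both signs. If the lemma failed for every $\nu=1/n$ and $R=L_0=n$, we would obtain sequences contradicting one of these two facts.
\end{proof}

\subsection{From the error to a potential}

The error $\Delta\psi_0$ cannot be divided by $\psi_0$. The next lemma removes it from the set where $\psi_0$ is small.

\begin{lem}\label{lem:abs}
Let $V>0$ satisfy $|\nabla\log V|\le C_0\tau$ on $U_2$. There are $\theta_0,C>0$, depending only on $d$ and $C_0$, with the following property. Suppose that a measurable set $\mathcal B\subset U$ occupies at most a fraction $\theta\le\theta_0$ of each ball $B(x,1/\tau(x))$, $x\in U$, and that $|g|\le\tau^2V$. Then there is $w$, locally in $W^{2,s}(U_2)$ for all $s<\infty$, with
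\[
\Delta w=-g\ \text{ a.e. on }\mathcal B,\qquad|w|\le C\theta^{2/d}V,\qquad|\Delta w|\le C\tau^2V .
\]
\end{lem}
\begin{proof}
Cover $U$ by balls $D_l=B(z_l,1/\tau(z_l))$ whose triples have bounded overlap. Partition $\mathcal B$ into sets $\mathcal B_l\subset D_l$. Let $\eta_l$ be a standard cutoff supported in $3D_l$ and equal to $1$ on $2D_l$. Let $N$ be the fundamental solution of $\Delta$. For $f$ vanishing off $\mathcal B$ put
\[
\|f\|=\operatorname{ess\,sup}\frac{|f|}{\tau^2V},\qquad Tf=\sum_l\eta_l\,N*(1_{\mathcal B_l}f).
\]
On $3D_l$ both $\tau$ and $V$ are comparable to constants. Since $\int_{\mathcal B_l}|x-z|^{2-d}dz\le C|\mathcal B_l|^{2/d}$, we get $|Tf|\le C\theta^{2/d}V\|f\|$.

Write $\Delta Tf=f+T'f$. The term $T'f$ involves only derivatives of the $\eta_l$, which are supported away from $\mathcal B_l$. Hence $|T'f|\le C\theta\tau^2V\|f\|$. For small $\theta$, a Neumann series solves $f+1_{\mathcal B}T'f=-1_{\mathcal B}g$ with $\|f\|\le2$. Take $w=Tf$.
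\end{proof}

\begin{lem}\label{lem:pot}
For large $L$ there are a layer $Z=\{x\in Q:|t-t_0/2|<s_0\}$ of thickness at most $1/\tau$ and a function $\psi$, locally in $W^{2,s}(U_2)$ for all $s<\infty$, such that $|\psi-\psi_0|\le CHA$ and
\[
\Delta\psi=q\psi\ \text{ in }U,\qquad|q|\le C\tau^2H,\qquad q=0\ \text{ in }Z .
\]
Moreover $\nabla\psi\ne0$ at every zero of $\psi$ in $Z$.
\end{lem}
\begin{proof}
We apply Lemma \ref{lem:abs} with the weights $HA$ and $e^{2\Phi}$, for which $C_0$ does not depend on $L$ or $\lambda$. Fix a small $\theta$, and take $\nu$ and $R$ from Lemma \ref{lem:nondeg} with $\theta/2$. Choose $s_0$ so small that
\[
\mathcal B=Z\cup\{x\in U:|\psi_0|<\nu A\}
\]
has density at most $\theta$.

With $V=HA$ we obtain $w$ such that $\Delta(\psi_0+w)=0$ on $\mathcal B$ and $|w|\le CHA$. With $V=e^{2\Phi}$ and $g$ a multiple of $\Delta V$, we obtain a correction $w_*$ of $V$ such that
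\[
\Delta w_*=0\text{ on }\mathcal B,\qquad V/2\le w_*\le2V,\qquad|\Delta w_*|\le C\tau^2V ,
\]
provided that $\theta$ was chosen small enough.

Both $\psi_0+w$ and $w_*$ are harmonic in $Z$. By Sard's theorem there is $c_*\in(0,1)$ such that $-c_*$ is a regular value of $(\psi_0+w)/w_*$ in $Z$. Set $\psi=\psi_0+w+c_*w_*$. Since $e^{2\Phi}\le HA$, we have $|\psi-\psi_0|\le CHA$ and $|\Delta\psi|\le C\tau^2HA$. For large $L$,
\begin{equation}\label{eq:close}
|\psi-\psi_0|\le CL^{-1/2}A\le\nu A/2 .
\end{equation}
Thus $|\psi|\ge\nu A/2$ on $U\setminus\mathcal B$. Put $q=\Delta\psi/\psi$ there and $q=0$ on $\mathcal B$.
\end{proof}

\subsection{From the potential to a conductivity}

Let $G$ be the open set obtained from $U$ by removing the zeros of $\psi$ that lie outside $Z$.

\begin{lem}\label{lem:gauge}
For large $L$ there is $m\in H^1_{\rm loc}(U)$ with $\Delta m=qm$ in $G$, $|m-1|\le1/4$ and $m-1\in W^{1,p}_0(U)$. For $x\in U$ and $D=B(x,1/\tau(x))$ it satisfies
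\begin{equation}\label{eq:cacc}
\int_{D\cap U}|\nabla m|^2\le C\tau(x)^2H(x)^2|D| .
\end{equation}
\end{lem}
\begin{proof}
Let $G_n=G\cap\{t>1/n\}$, and let $f\in H^1_0(G_n)$ solve $-\Delta f=\tau^2H$. Then $f$ is bounded and nonnegative, and its extension by zero satisfies $-\Delta f\le\tau^2H$. We claim that $S=\sup f/H$ is bounded independently of $n$, $L$ and $\lambda$.

Fix $x\in G_n$, write $\tau=\tau(x)$, and let $B=B(x,20R/\tau)$. On $B$ we have $f\le S'H(x)$ with $S'=(1+C/L)S$. The ball $B$ contains a ball $B'$ of radius $5R/\tau$ that is disjoint from $Z$. Apply Lemma \ref{lem:nondeg}(ii) at the center of $B'$. By \eqref{eq:close} it gives balls $B_\pm$ of radius $c/\tau$ on which $\pm\psi>0$.

The set $G_n\cap B'$ is the disjoint union of its open parts where $\psi>0$ and $\psi<0$. So $f1_{\{\psi>0\}}$ is also a subsolution in $B'$, and it vanishes on $B_-$. The mean value inequality on balls of radius $3R/\tau$ gives
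\[
f\le\bigl((1-c)S'+C\bigr)H(x)\qquad\text{on }B_+ .
\]
The mean value inequality for $f$ on $B$ then gives $f(x)\le((1-c')S'+C)H(x)$ with some $c'>0$. Hence $S\le(1-c')(1+C/L)S+C$, which proves the claim for large $L$.

By comparison, the solution in $H^1_0(G_n)$ of $\Delta f=g$ satisfies $|f|\le CH$ whenever $|g|\le\tau^2H$. We have $|q|\le C\tau^2H$ and $H\le L^{-1/2}$. For large $L$, the contraction principle in the norm $\sup|f|/H$ therefore gives $f_n\in H^1_0(G_n)$ with
\[
\Delta f_n=q(1+f_n),\qquad|f_n|\le CH\le1/4 .
\]
Caccioppoli's inequality gives \eqref{eq:cacc} for $f_n$. By H\"older's inequality on a covering by such balls and Lemma \ref{lem:est},
\[
\int_U|\nabla f_n|^p\le C\int_{U_2}(\tau H)^p<\infty .
\]
Let $m-1$ be a weak limit of a subsequence of $f_n$.
\end{proof}

We now fix $L$ and $\lambda$ and collect the result of this section.

\begin{thm}\label{thm:van}
There is a conductivity $\gamma_*\in W^{1,p}_{\rm loc}(\R^d)$ with $1/2\le\gamma_*\le2$ and $\gamma_*=1$ outside $U$, and a function $u_*$, such that:
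\begin{itemize}
\item[(i)] $u_*$ is $\gamma_*$-harmonic in $U\cup(\R^d\setminus Q)$ and vanishes outside $Q$;
\item[(ii)] $\gamma_*$ and $u_*$ are smooth in $Z$, and $\nabla u_*\ne0$ at every zero of $u_*$ in $Z$.
\end{itemize}
\end{thm}
\begin{proof}
In $U$ put $\gamma_*=m^2$ and $u_*=\psi/m$. Extend $\gamma_*$ by $1$ outside $U$ and $u_*$ by $0$ outside $Q$. For $\eta\in C_c^\infty(U)$ the function $\psi\eta$ is Lipschitz and vanishes off $G$, so it belongs to $H^1_0(G)$. By \eqref{eq:liou},
\[
\int\gamma_*\nabla u_*\cdot\nabla\eta=-\int q\psi\,m\eta+\int qm\,\psi\eta=0 .
\]
Interior estimates give $|\psi|+\tau^{-1}|\nabla\psi|\le CA\le Ce^{\Phi/2}$. With \eqref{eq:cacc}, the $H^1$ norm of $u_*$ on $U\cap\{t<s\}$ tends to zero faster than any power of $s$. Cutting off in $t$ shows that the extension is locally in $H^1$ and solves the equation across $\partial Q$. In $Z$ both $m$ and $\psi$ are harmonic, so (ii) follows from Lemma \ref{lem:pot}.
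\end{proof}

\section{Equal potentials at two points}\label{sec:tie}

We now connect the solution $u_*$ to a source in $P_1$ and a sink in $P_2$. All estimates must be uniform with respect to the conductivity inside these two cells. Put
\[
O=\{x\in Q:t>t_0/2\},\qquad O'=\{x\in Q:t>(t_0-s_0)/2\},\qquad Y=O'\setminus\overline O .
\]
Then $\overline Y\subset Z$. Fix a thinner closed layer $Y'\subset Y$.

Let $b$ be a conductivity equal to $1$ on $P_1\cup P_2$. A \emph{filling} of $b$ is any conductivity $\gamma$ that equals $b$ outside $S_1Q'\cup S_2Q'$. Given a filling and points $z_i\in S_iQ'$, let $\pi_i$ be the Poisson kernel of $P_i$ at $z_i$. Thus
\begin{equation}\label{eq:poisson}
h(z_i)=\int_{\partial P_i}\pi_ih\,dS
\end{equation}
for every $h$ that is $\gamma$-harmonic near $\overline P_i$.

The Green function of $P_i$ with pole $z_i$ is positive and harmonic in the collar $P_i\setminus S_i\overline{Q'}$. It vanishes on $\partial P_i$ and has flux one. Harnack's inequality and barriers in the collar therefore give
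\begin{equation}\label{eq:pi}
0\le\pi_i\le C,\qquad\int_{\partial P_i}\pi_i\,dS=1,
\end{equation}
with $C$ independent of the filling and of $z_i$. We write
\[
\Xi(\eta)=\int_{\partial P_1}\pi_1\eta\,dS-\int_{\partial P_2}\pi_2\eta\,dS .
\]

\begin{lem}\label{lem:match}
For every $\delta>0$ there are a number $I$ and a conductivity $b\in W^{1,p}_{\rm loc}(\R^d)$, with $b\ge1/2$ and $b=\gamma_*$ on $P_1\cup P_2$ and outside $O$, that have the following property. For every filling $\gamma$ and all $z_i\in S_iQ'$, the solution of
\[
\int_{O'}\gamma\nabla v\cdot\nabla\eta=I\,\Xi(\eta)\quad\forall\eta\in H^1_0(O'),\qquad v=u_*\text{ on }\partial O',
\]
satisfies $\|v-u_*\|_{C^4(Y')}<\delta$.
\end{lem}
\begin{proof}
We first use two perfect conductors. Let $\beta>\sup_{\overline Y}|u_*|$. By Vitali's covering theorem there are finite families of small disjoint closed balls centered on $\partial O$, each ball labeled $+$ or $-$, with the following properties. The unions $E^n_\pm$ of their traces on $\partial O$ satisfy
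\[
|\partial O\setminus(E^n_+\cup E^n_-)|\to0,\qquad\beta(1_{E^n_+}-1_{E^n_-})\to u_*\ \text{ weakly* in }L^\infty(\partial O).
\]
Since $d\ge3$, we can join the balls to the cells by disjoint thin tubes. This gives connected open sets $D_\pm\subset O$ with disjoint closures, such that $D_\pm$ contains the part in $O$ of every ball labeled $\pm$, $\overline P_1\subset D_+$ and $\overline P_2\subset D_-$.

For $e\in\R$ let $v_{n,e}$ minimize $\int_{O'}\gamma_*|\nabla v|^2$ subject to $v=u_*$ on $\partial O'$ and $v=e\pm\beta$ on $D_\pm$. By truncation, $|v_{n,e}|\le\beta+|e|$. So the traces on $\partial O$ converge weakly* to $u_*+e$. By the Poisson representation in $Y$, we get $v_{n,e}\to u_*+e\,v_1$ in $C^\infty_{\rm loc}(Y)$. Here $v_1$ is $\gamma_*$-harmonic in $Y$, equal to $1$ on $\partial O$ and to $0$ on $\partial O'$.

The net flux of $v_1$ through $Y$ is nonzero. That of $u_*$ is zero by Theorem \ref{thm:van}(i). The flux of $v_{n,e}$ is affine in $e$, so it vanishes for some $e_n\to0$. Fix $n$ so large that $v_\infty=v_{n,e_n}$ is within $\delta/2$ of $u_*$ in $C^4(Y')$. The currents leaving $D_+$ and $D_-$ sum to zero; call them $I$ and $-I$. Then $v_\infty$ is the unique minimizer of
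\[
J_\infty(v)=\tfrac12\int_{O'}\gamma_*|\nabla v|^2-I\bigl(v|_{D_+}-v|_{D_-}\bigr)
\]
among functions that equal $u_*$ on $\partial O'$ and are constant on $D_+$ and on $D_-$.

Now let $\chi\ge0$ be smooth and positive exactly on $(D_+\setminus\overline P_1)\cup(D_-\setminus\overline P_2)$. Both of these sets are connected. Put $b=\gamma_*(1+M\chi)$. Consider any sequence $M\to\infty$, with arbitrary fillings and points. The corresponding solutions $v_M$ minimize
\[
J_M(v)=\tfrac12\int_{O'}\gamma|\nabla v|^2-I\,\Xi(v),
\]
and $J_M(v_\infty)=J_\infty(v_\infty)$. By \eqref{eq:pi} and the trace inequality, $v_M$ is bounded in $H^1(O'\setminus(\overline P_1\cup\overline P_2))$, and $\int\chi|\nabla v_M|^2\le C/M$.

Any weak limit $v$ is therefore constant on $D_+\setminus\overline P_1$ and on $D_-\setminus\overline P_2$. Extend it to the cells by these constants. The traces on $\partial P_i$ converge in $L^2$, so \eqref{eq:pi} gives $\Xi(v_M)\to v|_{D_+}-v|_{D_-}$. Lower semicontinuity yields $J_\infty(v)\le J_\infty(v_\infty)$, hence $v=v_\infty$. Interior estimates give convergence in $C^4(Y')$. Since the fillings and points were arbitrary, one large $M$ works for all of them.
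\end{proof}

\begin{thm}\label{thm:tie}
For every $\delta\in(0,1/2)$ there is a conductivity $b\in W^{1,p}_{\rm loc}(\R^d)$, with $b\ge1/2$ and $b=1$ on $P_1\cup P_2$ and outside $Q$, that has the following property. For every filling $\gamma$ and all $z_i\in S_iQ'$ there is $m\in1+H^1_0(Q')$ such that
\begin{itemize}
\item[(i)] $|m-1|\le\delta$, $\int\gamma|\nabla m|^2\le\delta^2$, and $m$ is $\gamma$-harmonic in $P_1\cup P_2$;
\item[(ii)] $m(z_1)=m(z_2)$;
\item[(iii)] every function $h$ that is $m^2\gamma$-harmonic near $\overline Q$ satisfies $h(z_1)=h(z_2)$.
\end{itemize}
\end{thm}
\begin{proof}
Apply Lemma \ref{lem:match} with a small tolerance $\delta'$. The constants below depend neither on $b$ nor on the filling. Using a fixed cutoff that varies only in the interior of $Y'$, glue $v$ on the inner side to $u_*$ on the outer side. Call the result $\psi_1$. In $Y$ the error $g=\dv(\gamma_*\nabla\psi_1)$ is smooth, supported in $Y'$, and $O(\delta')$ in $C^2$.

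Let $\chi$ be a fixed cutoff that equals $1$ near $\{u_*=0\}\cap Y'$ and is supported where $\nabla u_*\ne0$. Put
\[
\psi_2=\psi_1-\frac{\chi g}{2\gamma_*|\nabla\psi_1|^2}\,\psi_1^2 .
\]
Then $\dv(\gamma_*\nabla\psi_2)=(1-\chi)g+O(\delta')\psi_1$ in $Y'$. There we also have $\psi_2=(1+O(\delta'))\psi_1$, and $|\psi_1|\ge c$ where $\chi\ne1$. So this expression equals $q\psi_2$, with $q$ supported in $Y'$ and $|q|\le C\delta'$. Thus $\psi_2\in H^1(\R^d)$ is supported in $\overline Q$ and
\begin{equation}\label{eq:psi2}
\int\gamma\nabla\psi_2\cdot\nabla\eta+\int q\psi_2\eta=I\,\Xi(\eta)\qquad\forall\eta\in H^1(\R^d).
\end{equation}

Outside $O$ we have $\gamma=\gamma_*\ge1/2$. By Poincar\'e's inequality in $Q'\setminus\overline O$, the form on the left of \eqref{eq:psi2} is coercive on $H^1_0(Q')$ for small $\delta'$. In particular $I\ne0$, because $\psi_2=u_*\not\equiv0$ near $\partial O'$.

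Coercivity also gives $m\in1+H^1_0(Q')$ with $\dv(\gamma\nabla m)=qm$ and
\[
\int\gamma|\nabla m|^2+\|m-1\|^2_{L^2(Q'\setminus O)}\le C\delta'^2 .
\]
Interior estimates give $|m-1|\le C\delta'$ near $Y'$, and the maximum principle extends this bound to $Q'$. This proves (i) for small $\delta'$.

Let $h$ be $m^2\gamma$-harmonic near $\overline Q$. By Lemma \ref{lem:liou}, $\dv(\gamma\nabla(mh))=q\,mh$. Test this equation with $\psi_2$ and compare with \eqref{eq:psi2}. We find $I\,\Xi(mh)=0$. By \eqref{eq:poisson}, $m(z_1)h(z_1)=m(z_2)h(z_2)$. The choice $h=1$ gives (ii), and (iii) follows.
\end{proof}

\section{Nonuniqueness}\label{sec:main}

Fix a point $z_0\in Q$, and let $K_n=\{S_\alpha z_0:|\alpha|=n\}$. These sets converge in the Hausdorff metric to the Cantor set $K=S_1K\cup S_2K\subset Q$. We first treat the finite sets $K_n$, with bounds that do not depend on $n$.

\begin{lem}\label{lem:finite}
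There are conductivities $\gamma_n$, equal to $1$ outside $Q'$, such that $\log\gamma_n$ is bounded in $L^\infty(\R^d)\cap W^{1,p}(\R^d)$ and every $\gamma_n$-harmonic function in $Q'$ is constant on $K_n$.
\end{lem}
\begin{proof}
Suppose that a conductivity lies between $e^{-1}$ and $e$ on $Q''\setminus\overline{Q'}$, and let $h$ be a solution in $Q''$. Apply Harnack's inequality to $h-\inf h$ and $\sup h-h$ on a closed surface in this collar, and the maximum principle inside it. We obtain
\begin{equation}\label{eq:osc}
\osc_{Q'}h\le\vartheta\osc_{Q''}h,
\end{equation}
where $\vartheta<1$ depends only on $Q'$ and $Q''$. Take $b$ from Theorem \ref{thm:tie} with $\delta=(1-\vartheta)/16$. Put
\[
b_n=\prod_{|\alpha|<n}b\circ S_\alpha^{-1}.
\]
At each point at most one factor differs from $1$. So $1/2\le b_n\le\sup b$, and $b_n=1$ on all the collars $S_\alpha(Q''\setminus\overline{Q'})$.

\emph{The construction.} Let $\gamma_0=1$. Given $\gamma_n$, apply Theorem \ref{thm:tie} to the filling
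\[
\gamma=b\,(\gamma_n\circ S_1^{-1})(\gamma_n\circ S_2^{-1})
\]
and to points $z_i\in S_iK_n$. Extend the resulting $m$ by $1$. Let $\chi\in C_c^\infty(Q')$ be a fixed cutoff equal to $1$ near $\overline Q$, and set
\[
m_{n+1}=m(z_1)^{-\chi}\,m,\qquad\gamma_{n+1}=m_{n+1}^2\gamma .
\]
Let $h$ be $\gamma_{n+1}$-harmonic in $Q'$. Near $\overline Q$ it is $m^2\gamma$-harmonic. By Lemma \ref{lem:liou}, both $m$ and $mh$ are $\gamma$-harmonic in $P_i$. By induction they are constant on $S_iK_n$. Parts (ii) and (iii) of Theorem \ref{thm:tie} now show that $h$ is constant on $K_{n+1}$ and that $m_{n+1}=1$ on $K_{n+1}$.

\emph{The uniform bound.} We prove by induction that $|\log(\gamma_n/b_n)|\le1$ and that, for $n\ge1$,
\begin{equation}\label{eq:decay}
|\log m_n|\le8\delta\vartheta^{|\alpha|}\quad\text{on }S_\alpha Q',\qquad|\alpha|\le n .
\end{equation}
Assume these statements up to the index $n$. For the empty word, \eqref{eq:decay} for $m_{n+1}$ follows from $|m-1|\le\delta$. For $1\le|\alpha|\le n+1$, the filling $\gamma$ lies between $e^{-1}$ and $e$ on $S_\alpha(Q''\setminus\overline{Q'})$. The function $m_{n+1}$ is $\gamma$-harmonic in each $P_i$, with oscillation at most $4\delta$. Since $S_iQ''\subset Q'$, repeated use of \eqref{eq:osc} gives
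\[
\osc_{S_\alpha Q'}m_{n+1}\le4\delta\vartheta^{|\alpha|}.
\]
The set $S_\alpha Q'$ contains a point of $K_{n+1}$, where $m_{n+1}=1$. This proves \eqref{eq:decay} for $m_{n+1}$.

Unrolling the recursion gives
\[
\log\frac{\gamma_{n+1}}{b_{n+1}}=2\sum_{|\alpha|\le n}\log m_{n+1-|\alpha|}\circ S_\alpha^{-1}.
\]
For $x\in Q'$, let $\alpha'$ be the longest word of length at most $n+1$ with $x\in S_{\alpha'}Q'$. Only initial segments $\alpha$ of $\alpha'$ contribute at $x$. By \eqref{eq:decay}, each contributes at most $16\delta\vartheta^{|\alpha'|-|\alpha|}$. The sum is at most $16\delta/(1-\vartheta)=1$, which closes the induction.

\emph{The gradient bound.} The fillings satisfy $\gamma\ge1/(2e)$. So Theorem \ref{thm:tie}(i) gives $\|\nabla\log m_{n+1}\|_{L^p}\le C$. The two copies of $\log\gamma_n$ have disjoint supports, and scaling yields
\[
\|\nabla\log\gamma_{n+1}\|_{L^p}\le(2\kappa^{d-p})^{1/p}\|\nabla\log\gamma_n\|_{L^p}+C .
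\]
By \eqref{eq:kappa} these norms stay bounded.
\end{proof}

The conductivities $\gamma_n$ are rebuilt at every stage and need not converge. The compactness argument of \cite{GJL} supplies a limit that retains their defining property.

\begin{lem}\label{lem:limit}
There is a conductivity $\gamma\in W^{1,p}(\Omega)$, equal to $1$ outside $Q'$, such that every $\gamma$-harmonic function in $H^1(\Omega)$ is constant on $K$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:finite} and Rellich's theorem, a subsequence of $\gamma_n$ converges in $L^1(\Omega)$ to a conductivity $\gamma\in W^{1,p}(\Omega)$. Let $u$ be $\gamma$-harmonic, and let $u_n$ be $\gamma_n$-harmonic with the same trace. By Lemma \ref{lem:cont}, $u_n\to u$ uniformly on $\overline Q$. Each $u_n$ is constant on $K_n$, and $K_n\to K$. Hence $u$ is constant on $K$.
\end{proof}

We can now prove the main result.

\begin{thm}\label{thm:main}
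Let $d\ge3$, let $\Omega\subset\R^d$ be a bounded Lipschitz domain, and let $1\le p<2$. There are scalar conductivities $\gamma\ne\tilde\gamma$ in $W^{1,p}(\Omega)$, bounded above and below by positive constants and equal to $1$ outside a compact subset of $\Omega$, such that
\[
\Lambda_\gamma=\Lambda_{\tilde\gamma}.
\]
In particular, uniqueness in Calder\'on's problem fails for conductivities in $\mathrm{BV}(\Omega)$.
\end{thm}
\begin{proof}
We may assume that $p>1$. Take $\gamma$ from Lemma \ref{lem:limit}. Let $\mu_0$ be the probability measure that gives mass $2^{-|\alpha|}$ to $S_\alpha K$, and put
\[
\mu=\mu_0|_{S_1K}-\mu_0|_{S_2K}.
\]
Then $\mu\ne0$ has total mass zero. Moreover $|\mu|(B(x,r))\le Cr^s$, where $s=\log2/\log(1/\kappa)>d-2$ by \eqref{eq:kappa}. The Green function of $-\dv(\gamma\nabla\cdot)$ in $\Omega$ is bounded by $C|x-z|^{2-d}$ \cite{LSW}. So the Green potential $w$ of $\mu$ is a nonzero element of $H^1_0(\Omega)\cap L^\infty(\Omega)$, and
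\begin{equation}\label{eq:w}
\int_\Omega\gamma\nabla w\cdot\nabla\eta=\int\eta\,d\mu
\end{equation}
for all $\eta\in H^1_0(\Omega)\cap C(\Omega)$.

If $\eta\in H^1(\Omega)$ is $\gamma$-harmonic, both sides of \eqref{eq:w} vanish: the left one because $w\in H^1_0(\Omega)$, and the right one by Lemma \ref{lem:limit}. Therefore \eqref{eq:w} holds for all $\eta\in H^1(\Omega)\cap C(\Omega)$. It follows that the zero extension of $w$ is harmonic in the connected set $\R^d\setminus\overline{Q'}$. Hence $w=0$ there.

Choose $\delta\ne0$ with $\|\delta w\|_{L^\infty}\le1/2$, and put
\[
\rho=1+\delta w,\qquad\tilde\gamma=\rho^2\gamma .
\]
Since $\rho\in H^1\cap L^\infty$ and $p<2$, this is a conductivity in $W^{1,p}(\Omega)$. It differs from $\gamma$ and equals $1$ outside $\overline{Q'}$.

Let $u$ be $\gamma$-harmonic with a Lipschitz trace $f$. Then $u$ is bounded, and it has a constant value $u_K$ on $K$. The function $\tilde u=u_K+(u-u_K)/\rho$ belongs to $H^1(\Omega)$ and also has trace $f$. By \eqref{eq:liou} and \eqref{eq:w}, for every $\eta\in C^\infty(\overline\Omega)$,
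\[
\int_\Omega\tilde\gamma\nabla\tilde u\cdot\nabla\eta
=\int_\Omega\gamma\nabla u\cdot\nabla(\rho\eta)-\delta\int(u-u_K)\eta\,d\mu
=\langle\Lambda_\gamma f,\eta\rangle .
\]
Thus $\tilde u$ is $\tilde\gamma$-harmonic and $\Lambda_{\tilde\gamma}f=\Lambda_\gamma f$. Lipschitz traces are dense in $H^{1/2}(\partial\Omega)$, so the two maps coincide.
\end{proof}

The result carries over to the complete electrode model used in \cite{GJL}.

\begin{cor}
The conductivities $\gamma$ and $\tilde\gamma$ give the same electrode voltages for every choice of electrodes, contact impedances and input currents. Hence, for $d\ge3$, no reconstruction method based on such data converges to the true conductivity for all conductivities in $\mathrm{BV}(\Omega)$.
\end{cor}
\begin{proof}
The potential $u$ and the voltages $(V_l)$ minimize
\[
\tfrac12\int_\Omega\gamma|\nabla u|^2+\tfrac12\sum_lz_l^{-1}\int_{e_l}(u-V_l)^2\,dS-\sum_lI_lV_l ,
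\]
where $e_l$, $z_l$ and $I_l$ are the electrodes, impedances and currents. Minimizing first over $u$ with a fixed trace $f$ replaces the volume integral by $\langle\Lambda_\gamma f,f\rangle$. So the voltages depend on $\gamma$ only through $\Lambda_\gamma$.
\end{proof}

\section{Concluding remarks}\label{sec:con}

In three or more dimensions, boundary data do not determine a bounded, uniformly positive scalar conductivity in $W^{1,p}$ for any $p<2$. The convergence of finite element approximations to a minimizer of the Tikhonov functional \cite{GJL} is not affected. However, a bound on the total variation does not by itself identify the true conductivity, even with exact and complete data.

The restriction $p<2$ enters twice: in the sum over the tubes in Lemma \ref{lem:est}, and in \eqref{eq:kappa}, where the Cantor set must have positive capacity. Our argument therefore does not address the range $2\le p<d$. The examples also have a large contrast, which we have not tried to estimate, and structure on infinitely many scales.

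\end{document}
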